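# Real-analytic strictly convex billiards with positive metric entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth convex billiard table of positive curvature, the disc included, is a $C^\infty$ limit of real-analytic tables whose billiard maps have positive entropy with respect to Liouville measure. In these tables an open non-uniformly hyperbolic region coexists with a positive-measure family of KAM curves. This solves the problem of the existence of smooth convex billiards with positive metric entropy.

## 1. Introduction

Can KAM tori coexist with chaotic motion on a set of positive measure in a natural Hamiltonian system? For twist maps this is the first of Katok's "five most resistant problems" [K2]. The question also motivates the work of Chen, Hu, Pesin and Zhang [CHPZ]. They construct a Hamiltonian flow with regular and chaotic sets of positive volume, and note that its regular part does not consist of KAM tori.

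**Previous results.** Berger and Turaev [BT] proved that an area-preserving surface map with a non-hyperbolic periodic point is a $C^\infty$ limit of maps with positive metric entropy. Berger [Be] obtained analytic examples of coexistence on every surface. Burago, Chen and Ivanov [BCI] treated nearly integrable Hamiltonians. In 2026 positive metric entropy was proved for the standard map at large parameters [O, S] and for some metrics near the round sphere [LLUZ].

For Birkhoff billiards the problem has remained open. Gutkin [G, Problem 2] asks for a strictly convex $C^1$ table, and for a convex $C^2$ table, with positive metric entropy. The smooth strictly convex case is recorded as open in 2026 in [DLG]. The known convex examples are not $C^2$: they include Bunimovich's stadium [Bu], its generalizations, and the ergodic lemon tables of Fan and Hasselblatt [FH], which have corners. For smooth and analytic tables, generic chaos is known in the topological sense [BDLGT, BFLS], but horseshoes have measure zero.

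The difficulty is that a table is described by one function of one variable. A billiard map therefore admits no perturbation localized in phase space.

**New results.** Put $\mathbb T=\mathbb R/2\pi\mathbb Z$. We describe a table by its support function. The space of smooth convex tables with positive curvature is then
$$\mathcal B=\{h\in C^\infty(\mathbb T):h+h''>0\},$$
with the $C^\infty$ topology. Let $T_h$ be the billiard map. If $h$ is real-analytic, so is the boundary.

**Theorem A.** *Every non-empty open subset of $\mathcal B$ contains a real-analytic table $h$ for which $T_h$ has a non-empty open invariant set with non-zero Lyapunov exponents almost everywhere. The billiard map and the billiard flow of this table have positive entropy with respect to Liouville measure.*

By Lazutkin's theorem, the same table has invariant curves with zero exponents that fill a set of positive measure. We do not claim that positive entropy is generic, or that the chaotic set is dense.

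The proof also gives the billiard counterpart of the universality theorems of [GTS, GT]. A *renormalized iterate* of $T_h$ is a map $C^{-1}T_h^QC$ on the closed unit disc, where $C$ is a chart with constant Jacobian.

**Theorem B.** *For a residual set of $h\in\mathcal B$, every symplectic diffeomorphism of $\mathbb R^2$ is, on the unit disc, a $C^\infty$ limit of renormalized iterates of $T_h$.*

**Method.** From [BT] we take a map whose entropy stays positive as long as four curves stay invariant, and the idea of approximating it by Hénon-like maps (§2). There are three new ingredients.

1. A correction theorem makes prescribed closed curves exactly invariant using only functions of one variable, which may enter nonlinearly (§3).
2. Smooth solutions of this invariance problem can be approximated by analytic solutions (§4).
3. Near any table, a caustic with intermittent dynamics produces arbitrary compositions of Hénon-like maps (§6).

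**Tools.** Convergence of maps on Euclidean spaces means $C^\infty$ convergence on compact sets. Besides Pesin's entropy formula [P], we use two main external results.

**(L)** [L, KP] For $h\in\mathcal B$, the map $T_h$ has $C^\infty$ invariant curves with irrational rotation numbers, filling a set of positive measure. Each is the graph of the reflection angle over the boundary, and this function can be taken arbitrarily $C^1$-small.

**(H)** [H] Products, compositions and inverses of smooth maps are smooth tame operations. If a smooth tame family of linear maps has a continuous tame family of inverses, then the inverses are smooth tame (Theorem II.3.1.1). A smooth tame map between tame Fréchet spaces is locally surjective if its derivative has a smooth tame family of right inverses (Theorem III.1.1.3).

## 2. The island and Hénon words

Both lemmas in this section are known. We include proofs in the form we need. The first is due to Berger and Turaev [BT], building on Katok [K1].

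**Lemma 1.** *There are a symplectic diffeomorphism $F$ of $\mathbb R^2$, a closed disc $\mathbb D$, a compact domain $\Sigma\subset\operatorname{int}\mathbb D$, and an open neighbourhood $\mathcal V$ of $F|_{\mathbb D}$ with the following properties.*

- *The boundary $\Gamma=\partial\Sigma$ consists of four disjoint $F$-invariant real-analytic simple closed curves.*
- *If $G\in\mathcal V$ is symplectic and $G(\Gamma)=\Gamma$, then $G(\Sigma)=\Sigma$, and the top exponent of $G$ is at least $\log2$ almost everywhere on $\Sigma$.*

*Proof.* The automorphism $A=\begin{pmatrix}5&2\\2&1\end{pmatrix}$ of $\mathbb R^2/\mathbb Z^2$ fixes the four half-integer points. Around each, use polar coordinates $(t,\theta)$, with $\theta$ measured from an eigenline, and put $\varrho=t^2/2$. There $A$ is the time-one map of a Hamiltonian $\mathrm{const}\cdot\varrho\sin2\theta$ for the form $d\varrho\wedge d\theta$.

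Replace each of the four points by the circle $\varrho=0$ and divide by $z\mapsto-z$. We get a sphere with four holes $\Sigma$, carrying a smooth area form and a smooth symplectic map $F$.

Attach discs to three holes and an infinite half-cylinder to the fourth, continuing the coordinates to $\varrho<0$. Extend $F$ by cutting off the same Hamiltonian in $\varrho<0$. The resulting surface is a plane of infinite area, so it is symplectomorphic to $\mathbb R^2$ [GS].

Approximate each boundary curve by an analytic curve enclosing the same area. A Hamiltonian diffeomorphism carries the old curves to the new ones, and we conjugate by it.

Now let $G$ be close to $F$ and preserve $\Gamma$. It preserves the disc bounded by each curve, hence $\Sigma$. The map $E=F^{-1}G|_\Sigma$ is $C^2$-close to the identity. Near $\Gamma$ it has the form $(\varrho,\theta)\mapsto(\varrho a^2,\theta+b)$, where $a-1$ and $b$ are $C^1$-small. In the flat orthonormal coframe $(dt,t\,d\theta)$ its derivative is
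$$\begin{pmatrix}a+t^2a_\varrho&a_\theta\\ at^2b_\varrho&a(1+b_\theta)\end{pmatrix},$$
which is uniformly close to the identity.

So, in the flat structure of $\operatorname{int}\Sigma$, the derivative $DG$ is uniformly close to $\pm A$. It preserves a constant cone and expands its vectors by a factor at least $2$. Almost every orbit returns infinitely often to some compact subset of $\operatorname{int}\Sigma$, where the flat and smooth metrics are comparable. The claim follows. ∎

For $f\in C^\infty(\mathbb R)$ put
$$S_f(X,Y)=(X,Y+f'(X)),\qquad J(X,Y)=(Y,-X),\qquad H_f=JS_f .$$
A *word* of length $N$ is a composition of $N$ *letters* $H_f$. Since $H_0=J$ and $J^4=\mathrm{id}$, the words form a group. It contains every $S_f$, and hence $SL_2(\mathbb R)$. Since $H_{-X^2/2}^3=\mathrm{id}$, every word can be given odd length.

**Lemma 2** (Turaev [T]). *Every symplectic diffeomorphism $\Theta$ of $\mathbb R^2$ is a limit of words.*

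*Proof.* The path $t^{-1}(\Theta(tz)-\Theta(0))+t\Theta(0)$ joins $\Theta$ to a linear map. Hence $\Theta$ is the time-one map of a time-dependent Hamiltonian. On a given compact set it is therefore approximated by compositions of short-time flows of polynomial Hamiltonians.

Every polynomial is a finite sum of polynomials in single linear forms. The flow of each summand is linearly conjugate to a family of maps $S_f$, so it consists of words. The Lie–Trotter formula finishes the proof. ∎

## 3. Making the curves invariant

Parametrize $\Gamma$ by arclength, writing $\gamma(s)$ for the point and $\nu(s)$ for the unit normal. Let $\Lambda$ be a finite disjoint union of circles.

A *chain* is a list $\iota$ of smooth maps $\iota_j^\pm(u,\eta,\zeta_0,\zeta_1)$, $1\le j\le M$, from compact smoothly bounded domains in $\Lambda\times\mathbb R^3$ to $\mathbb R^2$. We also allow the intermediate pairs $\iota_j^+,\iota_{j+1}^-$ to take values in a cylinder. For $V\in C^\infty(\Lambda)$ put
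$$\iota^\pm_{j,V}(u,\eta)=\iota_j^\pm(u,\eta,V(u),V'(u)),$$
$$G_V=\iota^+_{M,V}(\iota^-_{M,V})^{-1}\circ\dots\circ\iota^+_{1,V}(\iota^-_{1,V})^{-1}.$$
One should think of $\iota_{j,V}^-$ and $\iota_{j,V}^+$ as the incoming and outgoing rays at the point $u$ of a mirror with shape $V$.

The pair $(\iota,V)$ *closes* if the maps $\iota^\pm_{j,V}$ are diffeomorphisms onto their images, $G_V$ is defined near $\Gamma$ within the interiors of the domains, and $G_V$ maps each component of $\Gamma$ onto itself.

For a pair near one that closes, and for $s\in\Gamma$, consider the equations
$$\begin{aligned}\gamma(s_0)&=\iota^-_{1,V}(u_1,\eta_1),\\ \iota^+_{j,V}(u_j,\eta_j)&=\iota^-_{j+1,V}(u_{j+1},\eta_{j+1})\quad(j<M),\\ \iota^+_{M,V}(u_M,\eta_M)&=\gamma(s)+e\,\nu(s)\end{aligned}\tag{1}$$
in the unknown $z=(s_0,u_1,\eta_1,\dots,u_M,\eta_M,e)$. At the closing pair the Jacobian in $z$ is invertible, because $DG_V\gamma'$ is transverse to $\nu$. So (1) has a locally unique solution $z(s)$, and by (H) it is a smooth tame function of $(\iota,V)$. We call $e=e(\iota,V)\in C^\infty(\Gamma)$ the *defect*.

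Let $\mathcal K$ be the space of locally constant functions on $\Gamma$. A parallel curve at small non-zero distance encloses a different area. This gives the following observation.

**(Area)** *If $G_V$ extends to a symplectic embedding of $\mathbb D$ and its defect is a small element of $\mathcal K$, then the defect is zero.*

Differentiating (1) shows that the derivative of $e$ with respect to $V$ has the form
$$A_{\mathbf d}v=\sum_{j=1}^M\big(a_j\cdot v'\circ u_j+b_j\cdot v\circ u_j\big).$$
Here the *datum* $\mathbf d=(u_j,a_j,b_j)_j$ consists of smooth maps $u_j:\Gamma\to\Lambda$ and smooth functions $a_j,b_j$ on $\Gamma$. It too is a smooth tame function of $(\iota,V)$. For $\kappa\in\mathcal K$ write $\hat A_{\mathbf d}(v,\kappa)=A_{\mathbf d}v+\kappa$.

A datum is *admissible* if it satisfies two conditions.

- **(D)** For each $s\in\Gamma$ there is $j$ with $a_j(s)u_j'(s)\ne0$ such that $|u_i'(t)|<|u_j'(s)|$ whenever $u_i(t)=u_j(s)$ and $(i,t)\ne(j,s)$.
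- **(R)** The range of $\hat A_{\mathbf d}$ is dense in $C^\infty(\Gamma)$.

A change of $V$ aimed at one point of $\Gamma$ also affects other points. Condition (D) says that these side effects are stretched, so that their high derivatives are small.

Let $\|\cdot\|_r$ be the sum of the sup norms of the derivatives of order at most $r$.

**Lemma 3.** *If $\mathbf d_*$ is admissible, then so is every nearby $\mathbf d$, and $\hat A_{\mathbf d}$ has a smooth tame family of right inverses near $\mathbf d_*$.*

*Proof.* **Step 1: a uniform form of (D).** There are $\mu<1$, a finite cover of $\Gamma$ by open arcs $I_\alpha$, and indices $j_\alpha$ such that the following holds for all $\mathbf d$ that are $C^1$-close to $\mathbf d_*$. On $\overline{I_\alpha}$ the map $u_{j_\alpha}$ is an embedding and $a_{j_\alpha}\neq0$, and
$$|u_i'(t)|\le\mu|u'_{j_\alpha}(s)|\quad\text{if }s\in I_\alpha,\ u_i(t)=u_{j_\alpha}(s),\ (i,t)\ne(j_\alpha,s).\tag2$$

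Indeed, suppose no such arc and constant existed around some $s$, with $j$ given by (D). We would get data tending to $\mathbf d_*$, points $s_n\to s$, and pairs $(i,t_n)\ne(j,s_n)$ with equal images and with derivative ratio at least $1-o(1)$. By (D), $(i,t_n)\to(j,s)$. This contradicts the uniform local injectivity of $u_j$ near $s$. Compactness gives the finite cover.

**Step 2: high frequencies.** Take a partition of unity $\chi_\alpha$ with compact supports in the arcs $I_\alpha$. Put $\phi_\alpha=(u_{j_\alpha}|_{I_\alpha})^{-1}$ and
$$Pe=\sum_\alpha(\chi_\alpha e/a_{j_\alpha})\circ\phi_\alpha ,$$
extending each term by zero. Let $\mathcal If$ be, on each circle of $\Lambda$, the mean-zero primitive of $f$ minus its mean.

Write $A_{\mathbf d}\mathcal IPe=e+Ke$. The summand $e=\sum\chi_\alpha e$ comes from the branches on which $\phi_\alpha\circ u_{j_\alpha}=\mathrm{id}$. The remainder $Ke$ has two kinds of terms:

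- the other branches of $a_i\cdot(\chi_\alpha e/a_{j_\alpha})\circ\phi_\alpha\circ u_i$, on which $|(\phi_\alpha\circ u_i)'|\le\mu$ by (2);
- the terms containing the means of $Pe$ or the primitive $\mathcal IPe$, which gain a derivative.

The chain rule and interpolation of the norms of $\mathbf d$ give
$$\|Ke\|_r\le C_0\mu^r\|e\|_r+C_r\sum_{l<r}\|e\|_l\,(1+\|\mathbf d\|_{r+1})^{1-l/r},$$
where $C_0$ does not depend on $r$. Fix $r_0\ge1$ with $C_0\mu^{r_0}\le1/64$. By $\|e\|_l\le C_r\|e\|_r^{l/r}\|e\|_0^{1-l/r}$ and Young's inequality,
$$\|Ke\|_r\le\tfrac1{32}\|e\|_r+C_r(1+\|\mathbf d\|_{r+1})\|e\|_0\qquad(r\ge r_0).\tag3$$

**Step 3: low frequencies.** Let $\Pi$ be a Fejér mean on each circle of $\Gamma$. Then $\|(1-\Pi)e\|_r\le2\|e\|_r$, and $\|(1-\Pi)e\|_0\le o(1)\|e\|_1$ as the order of $\Pi$ grows. By (3), we can fix the order so that $K(1-\Pi)$ has norm at most $1/8$ on $C^{r_0}$ for all $\mathbf d$ in a small $C^{r_0+1}$-ball $\mathcal N$ about $\mathbf d_*$.

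By (R), there is a linear map $R$ from the finite-dimensional range of $\Pi$ to $\{\text{trigonometric polynomials on }\Lambda\}\times\mathcal K$ such that
$$\|(\hat A_{\mathbf d}R-1)\Pi\|_{C^{r_0}\to C^{r_0}}<1/8\tag4$$
at $\mathbf d_*$. Shrink $\mathcal N$ so that (4) holds throughout it. This is the only use of (R).

**Step 4: inversion.** Put
$$Be=(\mathcal IP(1-\Pi)e,\,0)+R\Pi e,\qquad \hat A_{\mathbf d}B=1+E.$$
Then, for $r\ge r_0$,
$$\|Ee\|_{r_0}\le\tfrac14\|e\|_{r_0},\qquad \|Ee\|_r\le\tfrac14\|e\|_r+C_r(1+\|\mathbf d\|_{r+1})\|e\|_0 .\tag5$$
It follows that
$$\|E^ne\|_r\le4^{-n}\|e\|_r+n4^{1-n}C_r(1+\|\mathbf d\|_{r+1})\|e\|_{r_0}.$$
So the Neumann series for $(1+E)^{-1}e$ converges in every $C^r$, locally uniformly in $(\mathbf d,e)$, with tame bounds. By (H), $B(1+E)^{-1}$ is a smooth tame family of right inverses. In particular (R) holds on $\mathcal N$, and (D) holds there by (2). ∎

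**Proposition 4.** *Suppose $(\iota_*,V_*)$ closes and has admissible datum. If $\iota_n\to\iota_*$, there are $V_n\to V_*$ such that, for large $n$, the pair $(\iota_n,V_n)$ has defect in $\mathcal K$ and admissible datum.*

*Proof.* Consider the smooth tame map $(\iota,V,\kappa)\mapsto(\iota,e(\iota,V)+\kappa)$. Its derivative is triangular, so Lemma 3 gives it a smooth tame family of right inverses. By (H), the image of every neighbourhood of $(\iota_*,V_*,0)$ contains a neighbourhood of $(\iota_*,0)$. Admissibility is open by Lemma 3. ∎

## 4. Analytic solutions

**Proposition 5.** *Suppose the chain $\iota$ is real-analytic, $V_*$ is smooth, and $(\iota,V_*)$ closes with admissible datum $\mathbf d_*$. Then $V_*$ is a $C^\infty$ limit of real-analytic functions $V$ with $e(\iota,V)\in\mathcal K$.*

We keep the objects from the proof of Lemma 3. Let $\Gamma_\delta$ and $\Lambda_\delta$ be the complex strips of half-width $\delta$ around $\Gamma$ and $\Lambda$, and put $|e|_\delta=\sup_{\Gamma_\delta}|e|$. Holomorphic functions on these domains are taken to be real at real points.

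Fix $c>0$ with $c\le\mu|u'_{j_\alpha}|$ on $I_\alpha$, for all $\alpha$ and all $\mathbf d\in\mathcal N$. For $\mathbf d$ holomorphic on $\Gamma_\delta$ put
$$\Omega(\mathbf d,\delta)=\Lambda_{c\delta}\cup\bigcup_ju_j(\Gamma_\delta).$$
On this domain the linear equation can be solved with no loss of width.

**Lemma 6.** *Fix $C_1$. Suppose $\mathbf d\in\mathcal N$ extends holomorphically to $\Gamma_\delta$, with derivatives up to order $r_0+1$ bounded by $C_1$. If $\delta$ is small enough, the following hold for $\Omega=\Omega(\mathbf d,\delta)$, with constants independent of $\mathbf d$ and $\delta$.*

*(a) For $0<\sigma<\delta$, the $c\sigma/4$-neighbourhood of $\Omega(\mathbf d,\delta-\sigma)$ lies in $\Omega$.*

*(b) For every bounded holomorphic $e$ on $\Gamma_\delta$ there are a holomorphic $v$ on $\Omega$ and $\kappa\in\mathcal K$ with*
$$A_{\mathbf d}v+\kappa=e,\qquad\sup_\Omega|v|+|\kappa|\le C\delta^{-r_0}|e|_\delta.$$

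*Proof.* **Geometry of $\Omega$.** For real $s$ and $|y|<\delta$,
$$u_j(s+iy)=u_j(s)+iyu_j'(s)+O(\delta^2).\tag6$$
If $|u_j'(s)|\le c/2$, this point lies in $\Lambda_{3c\delta/4}$. Otherwise, on the square of half-side $\delta$ about $s$, the derivative $u_j'$ is within $O(\delta)$ of a real constant of modulus at least $c/2$. In that case the image of a disc of radius $\sigma$ in the square contains the disc of radius $c\sigma/4$ about the image of its centre. Also, the vertical segment from $u_j(s+iy)$ to $\Lambda$ lifts to a nearly vertical arc in the square.

This proves (a). It also shows that $\Omega$ contains the vertical segment from each of its points to $\Lambda$. Hence $\mathcal I$ acts on holomorphic functions on $\Omega$.

Fix $\mu'\in(\mu,1)$ and compact arcs $I'_\alpha\subset I_\alpha$ containing $\operatorname{supp}\chi_\alpha$ in their interiors. The map $u_{j_\alpha}$ is injective on the rectangle $Q_\alpha=I_\alpha+i(-\delta,\delta)$, and we again write $\phi_\alpha$ for its inverse.

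Let $\operatorname{Re}x\in u_{j_\alpha}(I_\alpha')$. Suppose that either $x\in\Lambda_{c\delta}$, or $x=u_l(t)$ with $t\in\Gamma_\delta$ and $(l,t)\notin\{j_\alpha\}\times Q_\alpha$. By (2), (6) and the choice of $c$, there is a real $s$ within $O(\delta^2)$ of $I_\alpha'$ with
$$|x-u_{j_\alpha}(s)|\le\mu\delta|u'_{j_\alpha}(s)|+O(\delta^2).$$
Therefore
$$x\in u_{j_\alpha}(Q_\alpha)\quad\text{and}\quad|\operatorname{Im}\phi_\alpha(x)|<\mu'\delta.\tag7$$
In particular, every point of $\Omega$ with real part in $u_{j_\alpha}(I'_\alpha)$ lies in $u_{j_\alpha}(Q_\alpha)$.

**A holomorphic version of $P$.** Put
$$\tilde\chi_\alpha(s+iy)=\sum_{l\le r_0+1}\chi_\alpha^{(l)}(s)(iy)^l/l!\,.$$
These functions sum to $1$, and $\bar\partial\tilde\chi_\alpha$ is $y^{r_0+1}$ times a smooth function of $s$. Define
$$f=\sum_\alpha(\tilde\chi_\alpha e/a_{j_\alpha})\circ\phi_\alpha,$$
extending the terms by zero. By the preceding paragraph, $f$ is smooth on $\Omega$. It equals $Pe$ on $\Lambda$, and $|\bar\partial f|\le C\delta^{r_0+1}|e|_\delta$.

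On a cylinder $\mathbb C/L\mathbb Z$, the locally integrable kernel $L^{-1}\cot(\pi x/L)$ is a fundamental solution of $\bar\partial$. Subtract from $f$ the convolution of $\mathbf 1_\Omega\bar\partial f$ with this kernel, and call the result $\tilde Pe$. It is holomorphic on $\Omega$ and real on $\Lambda$. Moreover,
$$\sup_\Omega|\tilde Pe-f|\le C\delta|e|_\delta,\qquad\|\tilde Pe-Pe\|_{C^{r_0}(\Lambda)}\le C\delta|e|_\delta.\tag8$$

The first bound is immediate. For the second, (7) and Cauchy's estimates show that on $\Lambda_{c\delta}$ the derivatives of $\bar\partial f$ of order $l\le r_0$ are $O(\delta^{r_0+1-l}|e|_\delta)$. Split $\bar\partial f$ by a cutoff in $\operatorname{Im}x$ that equals $1$ on $\Lambda_{c\delta/2}$ and is supported in $\Lambda_{c\delta}$. Differentiate the density in the inner part and the kernel in the outer part. Each derivative costs a factor $O(\delta^{-1})$, which gives (8).

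**Inversion.** Define $\tilde B$ like $B$, with $\tilde P$ in place of $P$, and write $\hat A_{\mathbf d}\tilde B=1+\tilde E$. The operator $\Pi$ averages real translations, so it does not increase the sup norm on any strip. From (5) and (8),
$$\|\tilde Ee\|_{r_0}\le\tfrac14\|e\|_{r_0}+C\delta|e|_\delta.$$

Next we estimate $A_{\mathbf d}\mathcal I\tilde Pe-e$ on $\Gamma_\delta$. In $\sum_j a_j\cdot f\circ u_j$ the main branches add up to $e$. By (7), the other branches evaluate $e$ only on $\Gamma_{\mu'\delta}$. The means and the primitive of $\tilde Pe$ are $O(\|e\|_0+\delta|e|_\delta)$, because the vertical segments have length $O(\delta)$. The finite-rank part of $\tilde E$ is $O(\|e\|_0)$. Hence, for small $\delta$,
$$|\tilde Ee|_\delta\le C|e|_{\mu'\delta}+C\delta|e|_\delta\le\tfrac14|e|_\delta+C_2\|e\|_0 .$$
The last step uses the three-lines inequality $|e|_{\mu'\delta}\le|e|_\delta^{\mu'}\|e\|_0^{1-\mu'}$ and Young's inequality.

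So for small $\delta$ the operator $\tilde E$ has norm at most $1/2$ with respect to $|e|_\delta+4C_2\|e\|_{r_0}$. This norm lies between $|e|_\delta$ and $C\delta^{-r_0}|e|_\delta$. Take $(v,\kappa)=\tilde B(1+\tilde E)^{-1}e$. ∎

*Proof of Proposition 5.* Fix $r\ge r_0+4$. We run Newton's method on strips of width comparable to a small $\delta$.

**Start.** Let $V_0$ be the Fourier truncation of $V_*$ to frequencies at most $1/\delta$. Then $V_0-V_*=O(\delta^\infty)$ in $C^\infty(\Lambda)$. For each fixed $L$, every derivative of $V_0$ is bounded on $\Lambda_{L\delta}$ uniformly in $\delta$.

Continue the real solution $z_0(s)$ of (1) for $V_0$ into the complex domain by the implicit function theorem. While it stays within $L\delta$ of the real solution, the first derivatives of the equations are within $O_L(\delta)$ of their real values. So for small $\delta$, $|z_0'|$ is bounded independently of $L$. Taking $L$ large, we find that $z_0$ extends to $\Gamma_{2\delta}$, with each derivative bounded uniformly in $\delta$.

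Its component $e_0$ is $O(\delta^\infty)$ on $\Gamma$. The three-lines inequality gives $|e_0|_\delta=O(\delta^\infty)$.

**Induction.** Put
$$\delta_n=\delta(1+2^{-n})/2,\qquad\sigma_n=\delta_n-\delta_{n+1},\qquad b=r_0+5,\qquad\kappa_0=0.$$
We construct $\kappa_n\in\mathcal K$, functions $V_n$, and solutions $z_n$ of (1) for $V_n$, with data $\mathbf d_n$, such that:

- $z_n$ is holomorphic on $\Gamma_{\delta_n}$, and $V_n$ is holomorphic on $\Omega_n=\Omega(\mathbf d_n,\delta_n)\subset\Omega_0$;
- on these domains, $z_n-z_0$ and $V_n-V_0$ have $C^r$ norm at most $\sum_{l<n}\sigma_l<\delta$;
- $\varepsilon_n:=|e_n+\kappa_n|_{\delta_n}\le\sigma_n^{2b+r+2}$.

For small $\delta$ these conditions hold at $n=0$. They imply that the Jacobian of (1) is uniformly invertible along $z_n$, and that Lemma 6 applies to $\mathbf d_n$ with a fixed $C_1$.

If $\varepsilon_n=0$, we stop. Otherwise, use Lemma 6 to solve $A_{\mathbf d_n}v+\kappa=-(e_n+\kappa_n)$.

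Let $s\in\Gamma_{\delta_n-\sigma_n/2}$. By Lemma 6(a), the discs of radius $c\sigma_n/8$ about the points $u_j(s)$ lie in $\Omega_n$. Take a complex $\tau$ with $|\tau|\le\sigma_n^b/\varepsilon_n$. By Cauchy's estimates, replacing $V_n$ by $V_n+\tau v$ changes the equations (1) by $O(\sigma_n^3)$, in $C^1$, on the ball of radius $\sigma_n^2$ about $z_n(s)$. The contraction principle gives a unique solution $z(s,\tau)$ in that ball, holomorphic in $(s,\tau)$.

Put $V_{n+1}=V_n+v$, $\kappa_{n+1}=\kappa_n+\kappa$ and $z_{n+1}=z(\cdot,1)$. Since $\partial_\tau e|_{\tau=0}=A_{\mathbf d_n}v$, Cauchy's estimates in $\tau$ give
$$|z_{n+1}-z_n|\le C\sigma_n^{-b}\varepsilon_n,\qquad\varepsilon_{n+1}\le C\sigma_n^{-2b}\varepsilon_n^2.$$

The set $\Omega_{n+1}$ lies within $\sigma_n^2$ of $\Omega(\mathbf d_n,\delta_{n+1})$. By Lemma 6(a), its $c\sigma_n/8$-neighbourhood lies in $\Omega_n$. So on the new domains the $C^r$ norms of $v$ and $z_{n+1}-z_n$ are at most $C\sigma_n^{-b-r}\varepsilon_n\le\sigma_n$. For small $\delta$ all three conditions now hold at $n+1$.

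**Limit.** The functions $V_n$ converge on $\Lambda_{c\delta/2}$ to a holomorphic $V$ with $e(\iota,V)\in\mathcal K$ and $\|V-V_*\|_r\le2\delta$. Since $r$ is arbitrary and $\delta$ can be arbitrarily small, the proposition follows. ∎

## 5. An admissible word

A word $H_{f_{N-1}}\cdots H_{f_0}$ is the map $G_V$ of the chain
$$\iota_i^-=(u,\eta),\qquad\iota_i^+=J(u,\eta+\zeta_1),$$
with $V=(f_i)$. Only the values of $f_i$ on a bounded interval matter. We regard this interval as part of a long circle, with *a separate circle for each letter*.

**Proposition 7.** *Some word $G_*\in\mathcal V$ of odd length $N\ge3$ closes and has admissible datum.*

*Proof.* Given symplectic diffeomorphisms $\Theta_1,\dots,\Theta_M$ of the plane, consider
$$G_V=(\Theta_M^{-1}S_{V_M}\Theta_M)\cdots(\Theta_1^{-1}S_{V_1}\Theta_1)\,F.\tag9$$
This comes from a chain with a separate circle for each $V_j$. Namely, take $\iota_j^-=\Theta_j^{-1}(u,\eta)$ and $\iota_j^+=\Theta_j^{-1}(u,\eta+\zeta_1)$, and then replace $\iota_1^-$ by $F^{-1}\iota_1^-$.

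The chain closes at $V=0$, where $u_j(s)$ is the first coordinate of $\Theta_j\gamma(s)$. Up to sign, the normal component of a Hamiltonian vector field is the tangential derivative of the Hamiltonian. Hence
$$A_{\mathbf d}v=\pm\frac d{ds}\sum_jv_j\circ u_j,\qquad a_j=\pm u_j'.$$

*Condition (D).* Given $s$, apply a rigid motion that takes $\gamma(s)$ to the origin and makes $\Gamma$ transverse to the $Y$-axis there. Follow it by the flow of $\chi(X,Y)XY$. Here the bump function $\chi$ equals $1$ near the origin, and its support contains no other point of $\Gamma$ on the axis.

This flow preserves the axis and is the identity near the other intersection points. It multiplies $u'(s)$ by a factor as large as we wish. So (D) holds at $s$ and, as in Step 1 of Lemma 3, near $s$. Finitely many such maps $\Theta_j$ give (D) everywhere.

*Condition (R).* Construct $P$, $K$, $r_0$ and $\Pi$ as in Lemma 3, which requires only (D). Adding further maps $\Theta_j$, with new circles, does not affect these choices.

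Modulo $\mathcal K$, each function in the range of $\Pi$ is the derivative of a smooth function on $\Gamma$. Approximate the latter in $C^{r_0+1}$ by a polynomial in $(X,Y)$, and write that polynomial as a sum of polynomials in single linear forms. For a basis of the range of $\Pi$, only finitely many linear forms occur. Add rotations $\Theta_j$ whose first coordinates are proportional to these forms.

Now $R$ can be chosen to satisfy (4), and Step 4 of Lemma 3 shows that $\hat A_{\mathbf d}$ is onto. So the datum is admissible.

*Passing to a word.* By Lemma 2, approximate $F$ and the $\Theta_j$ by words. Their inverses then converge as well. Proposition 4 and (Area) give a small $V$ for which the approximating map (9) lies in $\mathcal V$, closes, and has admissible datum.

This map is a word in which each $V_j$ has its own letter, since $S_{V_j}=J^3H_{V_j}$. Make the length odd and at least $3$. Allowing the remaining letters to vary, each on its own circle, preserves (D) and (R). ∎

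## 6. Words inside billiards

We use the support-function description of the billiard map [BM]. Let $(x,w)\in\mathbb T\times\mathbb R$ denote the line $\{z:\langle z,(\cos x,\sin x)\rangle=w\}$, oriented by $(-\sin x,\cos x)$. Reflection with angle $\vartheta\in(0,\pi)$ at the boundary point with normal angle $\psi$ is
$$T_h:\ \big(\psi-\vartheta,\ h(\psi)\cos\vartheta-h'(\psi)\sin\vartheta\big)\longmapsto\big(\psi+\vartheta,\ h(\psi)\cos\vartheta+h'(\psi)\sin\vartheta\big).\tag{10}$$
Both sides parametrize the lines meeting the interior of the table, with Jacobian $-(h+h'')\sin\vartheta$. The Liouville measure is $dx\,dw$. Note that (10) has the form of one step of a real-analytic chain, with $\Lambda=\mathbb T$ and $V=h$.

### 6.1. An intermittent caustic

Let $\vartheta(\psi)$ be a smooth function with $0<\vartheta<\pi/2$ and $|\vartheta'|<1$. A graph $w=k(x)$ is invariant with this reflection angle exactly when
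$$k(\psi\pm\vartheta)=h\cos\vartheta\pm h'\sin\vartheta.\tag{11}$$
The induced circle map, lifted to $\mathbb R$, is given by $g(\psi-\vartheta)=\psi+\vartheta$. Differentiating gives
$$k'(\psi\pm\vartheta)=h'\cos\vartheta\mp h\sin\vartheta\pm d_\pm,\qquad d_\pm:=\frac{(h+h'')\sin\vartheta}{1\pm\vartheta'}>0,\qquad g'=\frac{d_-}{d_+}.\tag{12}$$

**Lemma 8.** *Let $\mathcal U\subset\mathcal B$ be open and non-empty. There are a trigonometric polynomial $k$, a smooth family $(h_\ell,\vartheta_\ell)$, $\ell_*\le\ell\le\ell_+$, of such solutions of (11) with $h_\ell\in\mathcal U$, a reduced fraction $p/q$, a point $x_0$, and $c_0>0$ such that*
$$\operatorname{rot}g_{\ell_*}=p/q<\operatorname{rot}g_\ell\quad(\ell>\ell_*),\qquad g_\ell^q(x_0)\ge x_0+2\pi p+c_0\quad(\ell\ge\ell_*).$$

*Proof.* Start with any table in $\mathcal U$ and an invariant curve given by (L). We use the classical string construction. Put
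$$\mathcal L(\psi,\vartheta,h)=2h\sin\vartheta-\int_{\psi-\vartheta}^{\psi+\vartheta}k.$$
Adding and subtracting the two equations (11) shows that they are equivalent to $\mathcal L_\vartheta=0$ and $\mathcal L=\ell$ for some constant $\ell$.

We have $\mathcal L_h=2\sin\vartheta$ and, by (12), $\mathcal L_{\vartheta\vartheta}=-(d_++d_-)$. So for every nearby $(k,\ell)$, the implicit function theorem, applied pointwise in $\psi$, gives a nearby solution $(h,\vartheta)$ with $h\in\mathcal U$. Moreover
$$\partial_\ell\vartheta=\frac{\cot\vartheta}{d_++d_-}>0,$$
so $g_\ell$ is strictly increasing in $\ell$.

In such a family the rotation number is strictly increasing at irrational values. We can therefore choose nearby $\ell_-<\ell_+$ and $p/q$ with $\operatorname{rot}g_{\ell_-}<p/q<\operatorname{rot}g_{\ell_+}$. Some intermediate $g_{\ell_0}$ has a periodic orbit of type $p/q$.

We may assume that this orbit is hyperbolic. If its multiplier is $1$, replace $k$ by $k+\varepsilon\beta'$, where $\beta$ is supported near one point of the orbit and has $\beta=\beta'=0$ and $\beta''=1$ at that point. Along the orbit, the equations $\mathcal L=\ell_0$, $\mathcal L_\vartheta=0$ and the values of $\vartheta,h,h'$ are unchanged. By (12), one $d_+$ increases by $\varepsilon$ and one $d_-$ decreases by $\varepsilon$. So the multiplier decreases.

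Now replace $k$ by a close trigonometric polynomial. The hyperbolic orbit and the strict inequalities for the rotation numbers persist. On one side of the orbit there is $x_0$ with $g_{\ell_0}^q(x_0)>x_0+2\pi p$. Let $\ell_*$ be the largest parameter with rotation number $p/q$. The conclusions follow from monotonicity. ∎

Fix an odd $N\ge3$. Take integers $m\to\infty$ and $m'$ with $qm'-pm=1$, and put
$$Q=Nm-q,\qquad P=Nm'-p.$$
Then $mP-m'Q=1$ and $qP-pQ=N$. So $P/Q$ is reduced and decreases to $p/q$.

By the intermediate value theorem there is a parameter $\ell$ for which $g=g_\ell$ satisfies $g^Q(x_0)=x_0+2\pi P$. These parameters tend to $\ell_*$. Put
$$x_j=g^j(x_0),\qquad\lambda_j=(g^j)'(x_0),\qquad \mathsf B=\sum_{0\le j<Q}\lambda_j^{-2}.$$
The *marked times* are $t_i=im$ for $0\le i<N$, and we set $t_N=Q$. In what follows, constants and the relation $\asymp$ are uniform in $m$.

**Lemma 9.** *For large $m$:*

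*(a) $\sum_{j\le Q}\lambda_j\le C$, and $\lambda_{t_i}\asymp1$ for $0\le i\le N$.*

*(b) Each marked point $x_{t_i}$ is at distance at least $1/C$ in $\mathbb T$ from every other point of the periodic orbit.*

*(c) $\mathsf B\to\infty$, and $\sum_{t_i\le j<t_{i+1}}\lambda_j^{-2}\asymp \mathsf B$ for each $i<N$.*

*Proof.* List all lifts of the orbit in increasing order as $(o_i)_{i\in\mathbb Z}$, with $o_0=x_0$. Then $o_{i+Q}=o_i+2\pi$ and $g(o_i)=o_{i+P}$. Therefore
$$g^q(o_i)=o_{i+N}+2\pi p,\qquad g^m(o_i)=o_{i+1}+2\pi m'.$$
The marked points are $o_0,\dots,o_{N-1}$, and $o_N-o_0\ge c_0$.

Let $I=[o_{-1},o_{N+1}]$. The intervals $g^jI$, $0\le j<Q$, cover each gap of the orbit exactly $N+2$ times. Since $\log g'$ is uniformly Lipschitz, $g^j$ has bounded distortion on $I$ for $j\le Q$. So $(g^j)'\asymp\lambda_j\asymp|g^jI|$ on $I$. This gives $\sum\lambda_j\le C$ and $\lambda_Q\asymp1$.

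The interval $g^mI$ contains a translate of $[o_0,o_N]$, so $(g^m)'\asymp1$ on $I$. This completes (a). It also shows that consecutive gaps in $I$ have comparable lengths, which gives (b).

Finally, $\lambda_{t_i+j}=(g^j)'(o_i)\lambda_{t_i}\asymp\lambda_j$ for $j\le m$. So the $N$ block sums in (c) are comparable term by term, except that the last block is $q$ terms shorter. The missing terms are bounded, because $\lambda_m\asymp1$. Also $\mathsf B\ge Q/C^2\to\infty$. This proves (c). ∎

Thus the orbit accumulates unbounded twist between marked points, while those points stay a definite distance from all its other points. This is what lets a $C^\infty$-small change of the table have an effect of order one after rescaling.

### 6.2. Rescaling

**Proposition 10.** *Let $\mathcal U\subset\mathcal B$ be open and non-empty, and let $N\ge3$ be odd. There are tables $h_n\to h_*\in\mathcal U$, a constant $c_1>0$, and the following objects for $i\in\mathbb Z/N$:*

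- *integers $m_{i,n}\ge1$, and real-analytic charts $C_{i,n}$ of the space of lines, with constant Jacobian, defined on discs exhausting $\mathbb R^2$;*
- *points $\psi_{i,n}\in\mathbb T$ at mutual distances at least $c_1$;*
- *non-zero numbers $\xi_{i,n}\to0$ and $\varepsilon_{i,n}$, with $\varepsilon_{i,n}\xi_{i,n}^{-r}\to0$ for every $r$;*
- *real numbers $\omega_i$, and smooth maps on domains exhausting $\mathbb R^4$ with*
$$\iota^-_{i,n}\to(u,\eta),\qquad\iota^+_{i,n}\to J(u,\eta+\zeta_1+\omega_iu).$$

*They have the following property. Fix $R$ and let $n$ be large. Let $W=(W_i)$ be smooth functions supported in $[-R,R]$, with $\|W_i\|_1\le R$, such that*
$$h_n^W(\psi):=h_n(\psi)+\sum_i\varepsilon_{i,n}W_i\Big(\frac{\psi-\psi_{i,n}}{\xi_{i,n}}\Big)$$
*belongs to $\mathcal B$. Then in the table $h_n^W$, for $|(u,\eta)|\le R$:*

1. *the line $C_{i,n}\,\iota^-_{i,n}(u,\eta,W_i(u),W_i'(u))$ is reflected at $\psi_{i,n}+\xi_{i,n}u$;*
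2. *its next $m_{i,n}-1$ reflections occur at distance at least $c_1$ from all the points $\psi_{l,n}$;*
3. *after these $m_{i,n}$ reflections it is the line $C_{i+1,n}\,\iota^+_{i,n}(u,\eta,W_i(u),W_i'(u))$.*

*Proof.* Let $h_n$ run through the tables chosen before Lemma 9. We omit the index $n$ and pass to subsequences freely.

**Step 1: passages between marked times.** Put $y=k(x)-w$. Near $y=0$,
$$T_h(x,y)=\big(g(x)+y\,\tau(x,y),\ y\,\varsigma(x,y)\big),$$
where $g,\tau,\varsigma$ have uniformly bounded derivatives of every order. Area preservation gives $\varsigma(x,0)=1/g'(x)$. From (10), $\tau(x,0)=2/((h+h'')\sin\vartheta)\asymp1$.

Put $\rho=1/\log \mathsf B$ and define, in the coordinates $(x,y)$,
$$D_j(X,Y)=\Big(x_j+\rho\lambda_jX,\ \frac{\rho}{\mathsf B\lambda_j}Y\Big).$$
For $j<Q$ we have $\mathsf B\lambda_j^2\ge1$, so both scale factors are at most $\rho\lambda_j$. Taylor's formula gives
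$$D_{j+1}^{-1}T_hD_j(X,Y)=(X+\beta_jY,\,Y)+O(\rho\lambda_j),\qquad\beta_j=\frac{\tau(x_j,0)}{\mathsf B\lambda_j\lambda_{j+1}},$$
in every $C^r$ norm on bounded sets.

By Lemma 9, the sum of the $\beta_j>0$ over each block $[t_i,t_{i+1})$ is $\asymp1$, and $\sum\rho\lambda_j=O(\rho)$. Change coordinates by the partial products of the linear shears, which are bounded. The steps then become $\mathrm{id}+O(\rho\lambda_j)$. By the chain rule and induction, every composition of consecutive steps is $O(\rho)$-close, in each $C^r$ on bounded sets, to the product of its shears.

Put $m_i=t_{i+1}-t_i$. At the end of the last block use the chart $D_0$, noting that $D_0^{-1}D_Q=\operatorname{diag}(\lambda_Q,\lambda_Q^{-1})$. Along a subsequence, the $N$ rescaled block maps converge to matrices $L_i\in SL_2(\mathbb R)$ with positive upper right entries $l_i$. Omitting the first step of a block does not change its limit, since $\beta_{t_i}\to0$.

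**Step 2: marked reflections.** Let $j$ be a marked time, and let $\psi_j$ be the point where the line $(x_j,k(x_j))$ is reflected. Write $\vartheta_j,\vartheta_j',d_{-,j}$ for the values at $\psi_j$. Add to $h$ the function
$$v(\psi)=-\frac{\rho^2}{2\mathsf B\sin\vartheta_j}W(u),\qquad\text{where }\psi=\psi_j+\frac{\rho\lambda_j}{1-\vartheta_j'}\,u.$$
Since $\lambda_j\asymp1$ and $\rho^{2-r}/\mathsf B\to0$ for every $r$, its amplitude and width are related as required.

Put $(\zeta_0,\zeta_1)=(W(u),W'(u))$. Parametrize the reflection angle at $\psi$ as $\tilde\vartheta=\vartheta(\psi)+\Delta$, where
$$\Delta=\frac{\rho}{\mathsf B\lambda_jd_{-,j}}\Big(\eta+\frac{1-\vartheta_j'}2\,\zeta_1\Big).$$
By (10)–(12), the incoming and outgoing lines are
$$x_\pm=\psi\pm\vartheta(\psi)\pm\Delta,\qquad y_\pm=d_\pm(\psi)\Delta+O(\Delta^2)-v\cos\tilde\vartheta\mp v'\sin\tilde\vartheta .$$
Here $O(\Delta^2)$ is $\Delta^2$ times a function of $(\psi,\Delta)$ with uniformly bounded derivatives, and
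$$v'\sin\vartheta_j=-\frac{\rho}{\mathsf B\lambda_j}\cdot\frac{1-\vartheta_j'}2\,\zeta_1.$$

These lines are smooth functions of $(u,\eta,\zeta_0,\zeta_1)$ and do not otherwise depend on $W$. Using $\lambda_{j+1}/\lambda_j=d_-/d_+=(1+\vartheta_j')/(1-\vartheta_j')$, we obtain
$$D_j^{-1}(x_-,y_-)\to(u,\eta),\qquad D_{j+1}^{-1}(x_+,y_+)\to(u,\eta+\zeta_1).$$

The remaining reflections of the block occur within $O(\rho)$ of those of the periodic orbit. By Lemma 9(b) they stay a fixed distance from all marked reflection points, so they take place on the unperturbed boundary. Composing with Step 1 gives maps $\iota_i^\pm$ with properties 1–3 and with limits $(u,\eta)$ and $L_i(u,\eta+\zeta_1)$.

**Step 3: normalization.** Since $N$ is odd, the equations $\alpha_i\alpha_{i+1}=l_i$, $i\in\mathbb Z/N$, have a positive solution. Composing the charts with $\operatorname{diag}(\alpha_i,\alpha_i^{-1})$ makes all the upper right entries equal to $1$. Each such matrix factors as
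$$\begin{pmatrix}a&1\\ad-1&d\end{pmatrix}=\begin{pmatrix}1&0\\d&1\end{pmatrix}J\begin{pmatrix}1&0\\a&1\end{pmatrix}.$$
Absorb the left factor into the next chart. We get lower triangular matrices $Z_i\in SL_2(\mathbb R)$ with $Z_{i+1}^{-1}L_iZ_i=JS_{\omega_iX^2/2}$.

Put $C_i=D_{t_i}Z_i$. Substitute $Z_i(u,\eta)$ for $(u,\eta)$, and $W_i(\cdot/\alpha_i)$ for $W$, so that $\zeta_1$ is replaced by $\zeta_1/\alpha_i$. This gives the stated limits. The charts have constant Jacobian, and they are analytic because $k$ is a trigonometric polynomial. ∎

## 7. Proofs of the theorems

*Proof of Theorem A.* Let $\mathcal U\subset\mathcal B$ be open and non-empty. Take the word $G_*=H_{f_{N-1}}\cdots H_{f_0}$ of Proposition 7, and apply Proposition 10 with this $N$.

**A smooth table.** Choose a compactly supported cutoff $\chi$ equal to $1$ near the first coordinates of $\mathbb D$ and of its images under all partial words $H_{f_i}\cdots H_{f_0}$. Put $V_{*,i}=\chi\cdot(f_i-\omega_iu^2/2)$, regarded as a function on a long circle.

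With this $V_*$, the limiting chain of Proposition 10 gives the map $G_*$. So it closes with admissible datum. By Proposition 4, there are $V_n\to V_*$ such that $(\iota_n,V_n)$ has defect in $\mathcal K$ and admissible datum.

Put $W_n=\chi V_n$, $\hat h_n=h_n^{W_n}$ and $Q_n=\sum_im_{i,n}$. Since $\varepsilon_{i,n}\xi_{i,n}^{-r}\to0$ for every $r$, we have $\hat h_n\to h_*\in\mathcal U$. By Proposition 10, the maps of these chains are the symplectic maps
$$C_{0,n}^{-1}\,T_{\hat h_n}^{Q_n}\,C_{0,n},$$
and they converge to $G_*$ on $\mathbb D$. For large $n$ they lie in $\mathcal V$, and by (Area) they preserve $\Gamma$. Fix such an $n$ with $\hat h_n\in\mathcal U$, and write $\hat h$, $Q$ and $C$ for $\hat h_n$, $Q_n$ and $C_{0,n}$.

**An analytic table.** For $h$ near $\hat h$, regard $C^{-1}T_h^QC$ as the map of a new chain, with $\Lambda=\mathbb T$ and $V=h$. It consists of $Q$ copies of (10), with $C^{-1}$ applied to the first incoming line and to the last outgoing line. This chain is real-analytic, and it closes at $\hat h$. We check that its datum is admissible.

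Varying $\hat h$ by $\sum_i\varepsilon_i(\chi v_i)((\psi-\psi_i)/\xi_i)$ has the same effect on the defect as varying $V_n$ by $v$ in the $N$-step chain. This gives (R).

For (D), fix $s$ and take the index $i$ supplied by the $N$-step datum. The corresponding marked reflection occurs at $\psi_i+\xi_iu_i(s)$. By Proposition 10, no reflection of the new chain with a different index occurs near $\psi_i$. The affine change of variable preserves the derivative inequalities in (D). Finally, test the preceding identity of variations on a $v_i$ that vanishes at $u_i(s)$ with non-zero derivative. This shows that the new coefficient of the first derivative is a non-zero multiple of $a_i(s)$. So (D) holds.

Proposition 5 now gives a real-analytic $h\in\mathcal U$ such that $G=C^{-1}T_h^QC$ lies in $\mathcal V$ and has a small defect in $\mathcal K$. By (Area), $G(\Gamma)=\Gamma$. By Lemma 1, the non-empty open set
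$$U=\bigcup_{0\le j<Q}T_h^j\,C(\operatorname{int}\Sigma)$$
is invariant, and the top exponent of $T_h$ is at least $(\log2)/Q$ almost everywhere on it. The other exponent is its negative.

Pesin's formula gives positive entropy for $G|_\Sigma$, and hence for $T_h$. Abramov's formula gives positive entropy for the billiard flow. ∎

*Proof of Theorem B.* Fix a symplectic diffeomorphism $\Theta$ of the plane and an integer $r\ge1$. The set of tables having a renormalized iterate at $C^r$ distance less than $1/r$ from $\Theta$ on the unit disc is open.

It is also dense. Approximate $\Theta$ by a word of odd length $N\ge3$ using Lemma 2, and apply Proposition 10 with $W_i=\chi\cdot(f_i-\omega_iu^2/2)$ as above. Intersecting these open dense sets over all $r$ and over a countable dense set of maps $\Theta$ proves the theorem. ∎
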